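\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\rem}{\par\medskip\noindent{\bf Remark: }}
\newcommand{\pf}{\par\noindent{\em Proof.}\quad}
\newcommand{\QED}{\hfill Q.E.D.\par\medskip}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\tth}{\widetilde{\theta}}
\newcommand{\ds}{\dot{s}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title{\bf Elliptic birational Weyl group action of Kac--Moody type}
\author{Claude}
\date{Autonomous unpublished manuscript}
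\maketitle

\begin{abstract}
We realize the Weyl group of any generalized Cartan matrix by birational
transformations of products of projective spaces of theta functions. The
realization contains Sakai's elliptic Painlev\'e equation and degenerates to
the action of Noumi and Yamada. It attaches to every affine root system
elliptic difference systems of Painlev\'e type in arbitrarily high dimension,
with $\tau$-functions, spaces of initial conditions and quadratic degree growth.
\end{abstract}

\section*{Introduction}

In this paper we construct an elliptic birational action of the Weyl group of
an arbitrary generalized Cartan matrix, and solve it by $\tau$-functions.
Two basic constructions of discrete Painlev\'e equations appear as special
cases. One is the action of Noumi and Yamada \cite{NY1,NY2}, which exists for
every root system but is of additive type. The other is Sakai's elliptic
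Painlev\'e equation \cite{S}, which heads the classification in dimension two
but is tied to the root system $E_8^{(1)}$.

Multiplicative actions for large classes of Dynkin diagrams are known from
rational varieties \cite{TT} and from cluster algebras \cite{IIO,MOT}. At the
elliptic level, the Cremona action on point configurations \cite{DO,Mu}
gives actions for the T-shaped diagrams \cite{KMNOY,ET}, and the theory of
elliptic difference equations gives further systems with symmetry of types $D$
and $E$ \cite{R2,OR}. To our knowledge no elliptic action for a general root
system was known. Our phase space, with its coordinates and symplectic form,
is modelled on the moduli spaces of Feigin and Odesskii \cite{FO}, as
described for finite type by Finkelberg, Matviichuk and Polishchuk \cite{FMP}.
Maps from a curve to a Kac--Moody flag scheme were studied in \cite{BFG}.
Our proof of the Weyl group relations applies the Gauss decomposition of
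\cite[Section 4]{NY2} at each point of the elliptic curve.

\par\medskip
The paper is arranged as follows. Section 1 states the four main theorems.
Section 2 treats the examples of rank two, Sakai's equation, and the limit to
the action of Noumi and Yamada. In Section 3 we linearize the action in highest
weight modules, which proves the Weyl group relations (Theorem \ref{A}).
The regularity of the $\tau$-functions (Theorem \ref{B}) is proved in Section 4.
In Section 5 we construct the spaces of initial conditions and compute degrees
(Theorem \ref{C}). Section 6 provides a second, commuting Weyl group in the
affine case (Theorem \ref{D}), and Section 7 contains some remarks.

\section{Summary of results}

\subsection{Elliptic realization of the Weyl group}

Let $A=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix (GCM) with $I$
finite, and let $W=\br{s_i\,(i\in I)}$ be its Weyl group. We call $i\ne j$
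{\em adjacent} if $a_{ij}\ne0$. Let $P$ be the free $\BZ$-module on the
$2|I|$ symbols $\Lambda_i,\alpha_i$. The group $W$ acts on $P$ by
\[
s_i\lambda=\lambda-\br{h_i,\lambda}\alpha_i,\qquad
\br{h_i,\Lambda_j}=\delta_{ij},\quad \br{h_i,\alpha_j}=a_{ij}.
\]
We put $Q=\bigoplus\BZ\alpha_i$, $Q_+=\sum\BZ_{\ge0}\alpha_i$ and
$\hgt(\sum b_j\alpha_j)=\sum b_j$.

Fix an elliptic curve $E=\BC/\Gamma$ and write $[z]$ for its Weierstrass sigma
function. The functions $C[z-x_1]\cdots[z-x_N]$ with $C\in\BC$ and
$x_1+\cdots+x_N=d$ form a vector space $\Theta(N,d)$ of dimension $N$.
We write $f\equiv g\bmod\theta$ if $(f-g)/\theta$ is holomorphic at the zeros
of $\theta$. A nontrivial line bundle of degree zero on $E$ has no cohomology,
and this gives the following interpolation property.
\begin{quote}
Let $0\ne\theta\in\Theta(N,d)$ and $d'-d\notin\Gamma$. A meromorphic function
with the quasi-periodicity of $\Theta(N,d')$, holomorphic at the zeros of
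$\theta$, is congruent modulo $\theta$ to exactly one element of $\Theta(N,d')$.
\end{quote}

Our data are positive integers $\mu=(\mu_i)_{i\in I}$ and a {\em parameter},
that is, an additive map $\kappa:P\to\BC$. Throughout the paper $\kappa$ is
{\em generic}: $\kappa(\lambda)\notin\Gamma$ for all $\lambda\ne0$.
We write $\kappa w=\kappa\circ w$, and set
\begin{equation}
Y_\kappa=\prod_{i\in I}\Theta(\mu_i,\kappa(\Lambda_i))\times
\Theta(\mu_i,\kappa(\Lambda_i-\alpha_i)).
\end{equation}
A point of $Y_\kappa$ is written $\theta=(\theta_i,\tth_i)_{i\in I}$, and we
put $F_i=\tth_i/\theta_i$. The {\em phase space}
$X_\kappa\simeq\prod_i\BP^{\mu_i-1}\times\BP^{\mu_i-1}$ is obtained by
projectivizing each of the $2|I|$ factors. For $i\in I$ we define a rational
map $S_i:Y_\kappa\dashrightarrow Y_{\kappa s_i}$, $\theta\mapsto\theta'$, by
\begin{equation}\label{def}
\begin{array}{lll}
\theta_i'=\tth_i,\quad&\tth_i'=-\theta_i,&\\[3pt]
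\theta_j'=\theta_j,&\tth_j'\equiv\tth_j\,F_i^{-a_{ij}}\bmod\theta_j\quad&(j\ne i).
\end{array}
\end{equation}
The congruence determines $\tth_j'$ by interpolation. We denote the induced
map $X_\kappa\dashrightarrow X_{\kappa s_i}$ by $s_i$.

For theta functions $f,g$ with zeros $x_r,y_s$, varying in fixed spaces
$\Theta(N,d)$ and $\Theta(N',d')$, we introduce the two-form
\begin{equation}\label{pair}
\br{f,g}=\sum_{r,s}\zeta(x_r-y_s)\,dx_r\wedge dy_s,\qquad \zeta(z)=[z]'/[z].
\end{equation}
If $A$ is symmetrizable, we choose nonzero $\epsilon_i$ with
$a_{ij}\epsilon_j=a_{ji}\epsilon_i$, order $I$ arbitrarily, and set
\begin{equation}
\Omega=\sum_{i}\epsilon_i\br{\theta_i,\tth_i}
+\sum_{i<j}\epsilon_ja_{ij}\br{\theta_i,\theta_j}.
\end{equation}

\begin{thm}\label{A}
Let $A$ and $\mu$ be arbitrary.
\begin{enumerate}
\item[$(1)$] The maps $s_i$ are birational and satisfy $s_i^2=1$ and
$(s_is_j)^{m_{ij}}=1$, where $m_{ij}=2,3,4,6$ for $a_{ij}a_{ji}=0,1,2,3$.
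They therefore define a right action
$X_\kappa\dashrightarrow X_{\kappa w}$, $\theta\mapsto\theta.w$, of $W$.
\item[$(2)$] If $A$ is symmetrizable, $\Omega$ is a rational symplectic form
on $X_\kappa$, and the action preserves it.
\end{enumerate}
\end{thm}

\subsection{$\tau$-Functions}

Let $e_i,f_i,h_i$ be the Chevalley generators of the Kac--Moody algebra of $A$,
and let $\frn_-$ be the subalgebra generated by the $f_i$. Let $L_k$ be the
irreducible module generated by a highest weight vector $\ket{k}$ with
$h_i\ket{k}=\delta_{ik}\ket{k}$. It is integrable and graded by
$\Lambda_k-Q_+$. Let $\widehat L_k$ be the product of its weight spaces.
The operator $\ds_i=\exp(e_i)\exp(-f_i)\exp(e_i)$ carries the weight $\gamma$
to $s_i\gamma$, so it acts on $\widehat L_k$.

Put $\Phi_a(z)=[z+a]/([z][a])$. When the $\theta_i$ have pairwise no common
zero, we define functions $n_\beta(z)$ $(\beta\in Q_+)$ with values in
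$U(\frn_-)_{-\beta}$ by $n_0=1$ and
\begin{equation}\label{rec}
n_\beta(z)=\sum_{i\in I}\sum_{l\ge1}\frac{(-1)^{l-1}}{l!}
\sum_{x\in E,\ \theta_i(x)=0}\ \Res_{y=x}\
\Phi_{\kappa(\beta)}(z-y)\,F_i(y)^l\,n_{\beta-l\alpha_i}(y)\,f_i^l\,dy .
\end{equation}
Here $n_{\beta'}=0$ for $\beta'\notin Q_+$, so the sum is finite. We set
\begin{equation}
n(z)=\sum_{\beta\in Q_+}n_\beta(z),\qquad
v_k(\theta;z)=\theta_k(z)\,n(z)\ket{k}\in\widehat L_k .
\end{equation}
For $\gamma\in W\Lambda_k$ the weight space of weight $\gamma$ is spanned by a
vector $\ds_{i_1}\cdots\ds_{i_p}\ket{k}$, unique up to sign. The coefficient of
this vector in $v_k$ is the {\em $\tau$-function} $\tau_\gamma(\theta;z)$.

For adjacent $i,j$, let $\Delta_{ij}=\Delta_{ji}\subset X_\kappa$ be the
hypersurface where $\theta_i$ and $\theta_j$ have a common zero. It is
irreducible, except that it is empty when $\mu_i=\mu_j=1$.

\begin{thm}\label{B}
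Let $A$ and $\mu$ be arbitrary.
\begin{enumerate}
\item[$(1)$] The action is linearized by the vectors $v_k$:
\begin{equation}\label{lin}
v_k(S_i\theta;z)=\ds_i\,v_k(\theta;z).
\end{equation}
Moreover $\tau_\gamma\in\Theta(\mu_k,\kappa(\gamma))$ for
$\gamma\in W\Lambda_k$, and for every $w\in W$
\begin{equation}\label{sol}
\theta.w=\bigl(\tau_{w\Lambda_k},\ \tau_{ws_k\Lambda_k}\bigr)_{k\in I}.
\end{equation}
\item[$(2)$] Let $\gamma=\Lambda_k-\beta\in W\Lambda_k$ with
$\beta=\sum b_j\alpha_j$. Then $\tau_\gamma$ is a polynomial in the $\tth_j$,
homogeneous of degree $b_j$ in $\tth_j$. It is rational in the $\theta_j$ and
homogeneous of degree $\delta_{jk}-b_j$ in $\theta_j$. Its poles on $X_\kappa$
lie on the $\Delta_{ij}$ and have order at most $\hgt\beta$.
\end{enumerate}
\end{thm}
Each step \eqref{def} divides by new resultants. Part (2) says that all of
them cancel except the initial ones. This is the elliptic counterpart of the
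regularity of the $\tau$-cocycle in \cite{NY2}.

\subsection{Spaces of initial conditions and degrees}

Suppose that $\mu_i\ge2$ for all $i$. For an ordered adjacent pair $(i,j)$, let
$C_{ij}\subset\Delta_{ij}$ be the locus where $\theta_i,\theta_j,\tth_j$ have a
common zero. It is irreducible of codimension two in $X_\kappa$. Near a general
point of $C_{ij}$, let $x,x'$ be the colliding zeros of $\theta_i,\theta_j$.
Then $t=x'-x$ and $c=\tth_j(x')$ are part of a coordinate system. We blow up
the ideal
\begin{equation}\label{blow}
(c,\ t^{-a_{ij}})
\end{equation}
for every $(i,j)$, and remove the proper transforms of all the $\Delta_{ij}$.
This gives a smooth variety $\widetilde X_\kappa$, well defined up to subsets
of codimension two. Its exceptional divisor $\CE_{ij}$ is $\{t=0\}$ in the
chart $(t,\,c/t^{-a_{ij}})$. We identify $P$ with $\Pic X_\kappa$ by taking
$\Lambda_k$ and $\Lambda_k-\alpha_k$ to be the hyperplane classes of
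$\theta_k$ and $\tth_k$.

For any $\mu$, let $\deg w$ be the sum of all partial degrees of the components
of $\theta\mapsto\theta.w$, written in lowest terms. Put
$|w|=\sum_k\hgt(\Lambda_k-w\Lambda_k)$.

\begin{thm}\label{C}
There is a constant $C=C(A,\mu)$ such that $\deg w\le C(|w|+1)$ for all
$w\in W$. If $\mu_i\ge2$ for all $i$, the following also hold.
\begin{enumerate}
\item[$(1)$] Every $w$ induces an isomorphism in codimension one
$\widetilde X_\kappa\dashrightarrow\widetilde X_{\kappa w}$. The lattice $P$
embeds in $\Pic\widetilde X_\kappa$, and pull-back acts on it as $w$.
\item[$(2)$] If $w\Lambda_k=\Lambda_k-\sum b_j\alpha_j$, the component
$\theta_k$ of $\theta.w$ has degree exactly $b_j$ in $\tth_j$.
In particular $\deg w\ge|w|$.
\item[$(3)$] The limit of $(\deg w^p)^{1/p}$ as $p\to\infty$ is the spectral
radius of $w$ on $Q$. If $A$ is affine and $w\ne1$ is a translation,
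$\deg w^p$ lies between two positive multiples of $p^2$.
\end{enumerate}
\end{thm}

\subsection{Elliptic Painlev\'e systems}

Let $A$ be of affine type, twisted or not, with null root $\delta$. The
translations in $W$ give commuting symplectic difference systems of dimension
$2\sum(\mu_i-1)$, with elliptic coefficients and step $\kappa(\delta)$.
Formula \eqref{sol} is their general solution. By Theorem \ref{C} their degrees
grow at most quadratically, so their algebraic entropy \cite{BV} vanishes.
For $\mu_i\ge2$ the growth is exactly quadratic and the singularities are
confined.

The systems have the largest symmetry when $\mu$ is a multiple of the null
coroot, that is, when $\sum_j\mu_ja_{ji}=0$ for all $i$. In this case put
\[
\alpha_i^*=\sum_ja_{ji}\Lambda_j-\alpha_i,\qquad
\pi_i=\prod_{j\ne i}\theta_j^{-a_{ji}},
\]
and let $\iota$ be the involution of $P$ that fixes the $\Lambda_i$ and
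exchanges $\alpha_i$ with $\alpha_i^*$. Since $\pi_i$ has degree $2\mu_i$, we
can define $\theta_i^*\in\Theta(\mu_i,\kappa(\Lambda_i-\alpha_i^*))$ by
$\tth_i\,\theta_i^*\equiv-\pi_i\bmod\theta_i$.

\begin{thm}\label{D}
The map $\iota:(\theta_i,\tth_i)_{i}\mapsto(\theta_i,\theta_i^*)_{i}$ is a
birational involution $X_\kappa\dashrightarrow X_{\kappa\iota}$ with
$\iota^*\Omega=-\Omega$, and $\iota W\iota$ commutes with $W$.
Hence $W\times W$ acts by canonical transformations.
\end{thm}
Thus the translations of one factor form an elliptic difference system on which
the whole of $W$ acts by B\"acklund transformations. This solves at the
elliptic level, for every affine root system, the problem posed in
\cite[Section 5]{NY1}. The root variables $\kappa(\alpha_i)$ and
$\kappa(\alpha_i^*)$ of the two factors determine $\kappa$ up to a shift of $z$.

\section{Examples}

\subsection{Rank two}

Let $I=\{0,1\}$ and put
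$(u_{-1},u_0,u_1,u_2)=(\tth_1,\theta_0,\theta_1,\tth_0)$. Applying $s_0$ and
$s_1$ alternately produces theta functions $u_p$ which satisfy, up to constant
factors,
\begin{equation}\label{chain}
u_{p+2}\,u_{p-1}^{\,m}\equiv u_{p-2}\,u_{p+1}^{\,m}\bmod u_p .
\end{equation}
Here $m=-a_{01}$ for odd $p$ and $m=-a_{10}$ for even $p$. By Theorem \ref{A}
the chain has period $6$, $8$, $12$ for $A_2$, $B_2$, $G_2$. For $A_2$ this is
visible directly. The quotient $(u_0u_3-u_{-1}u_2)/u_1$ is entire and satisfies
the congruence for $u_4$. Reducing the resulting Pl\"ucker relation modulo
$u_3$ gives $u_5=-u_{-1}$.

For $A_1^{(1)}$ we have $m=2$, and \eqref{chain} is an elliptic Painlev\'e
system. If $\mu_0,\mu_1\ge2$, the degrees of $u_p$ in $\tth_0$ and $\tth_1$ are
$\lfloor p^2/4\rfloor$ and $\lfloor(p-1)^2/4\rfloor$.

\subsection{Sakai's elliptic Painlev\'e equation}

The diagram $E_8^{(1)}$ has a branch node $o$ and three legs of lengths
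$1,2,5$. Take $\mu_o=2$ and $\mu_i=1$ otherwise, so that
$X_\kappa=\BP^1\times\BP^1$. Sending $x$ to the pair $(\theta_o,\tth_o)$ that
vanishes at $x$ embeds $E$ as a curve of bidegree $(2,2)$.
Put $d=\kappa(\Lambda_o)$. For a leg with nodes $i_1,\dots,i_\ell$, numbered
from $o$, mark on $E$ the points
\[
p_0=\kappa(\Lambda_{i_1}),\qquad
p_k=d-p_0+\kappa(\alpha_{i_1}+\cdots+\alpha_{i_k})\quad(1\le k\le\ell).
\]
There are eleven points in all, and they are very general on $E$.

The map $s_o$ exchanges the two factors and fixes the marked points. For
$k\ge2$, $s_{i_k}$ is the identity of $X_\kappa$ and exchanges $p_{k-1}$ with
$p_k$. The map $s_{i_1}$ fixes $\theta_o$, and multiplies the values of
$\tth_o$ at the zeros of $\theta_o$ by $[z-d+p_1]/[z-p_0]$. It is linear on each
fibre $\theta_o=\mathrm{const}$ and is the identity on $E$. It degenerates only
on the fibres through $p_0$ and $p_1$. It is therefore the elementary
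transformation centred at these two points. It contracts the two fibres to
$d-p_0$ and $d-p_1$, which are the new $p_1$ and $p_0$.

Blow up the eleven points. Let $H_1,H_2$ be the classes of the two rulings,
$H_1$ being that of $\theta_o=\mathrm{const}$, and let $G_k$ be the exceptional
classes of a leg. Then $s_o$, $s_{i_1}$, $s_{i_k}$ lift to isomorphisms, which
induce the reflections in
\begin{equation}\label{roots}
H_2-H_1,\qquad H_1-G_0-G_1,\qquad G_{k-1}-G_k .
\end{equation}
These nine classes restrict on $E$ to the points $-\kappa(\alpha_i)$.
Write $G_k,G_k',G_k''$ for the legs of lengths $1,2,5$, and put $H=H_1+H_2$.
The classes
\[
H-G_0-G_0'-G_0'',\quad H-G_1-G_0'-G_0'',\quad
2H-G_0-G_1-G_0'-G_1'-G_2'-2G_0''
\]
are represented by disjoint $(-1)$-curves and are orthogonal to \eqref{roots}.
Contracting them gives a rational surface with $K^2=0$ and smooth anticanonical
curve $E$. Its anticanonical class is
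\[
6H-3G_0-3G_1-4G_0'-2G_1'-2G_2'-5G_0''-G_1''-\cdots-G_5'',
\]
which is the null root of \eqref{roots}. Since the $E_8$ lattice is unimodular,
the classes \eqref{roots} form a root basis of $K^\perp$. We have obtained
Sakai's generic surface and his action of $W(E_8^{(1)})$ \cite{S}.
In particular, \eqref{rec} and \eqref{sol} express the general solution of the
elliptic Painlev\'e equation through a module of the affine Lie algebra
$E_8^{(1)}$.

\subsection{Limit to the action of Noumi and Yamada}

In terms of the poles $x_{i,r}$ and residues $c_{i,r}$ of $F_i$ we have
\[
F_i(z)=\sum_{r}c_{i,r}\,\Phi_{\kappa(\alpha_i)}(z-x_{i,r}),
\]
and \eqref{def} reads
\begin{equation}\label{res}
F_i\mapsto-1/F_i,\qquad
c_{j,r}\mapsto c_{j,r}\,F_i(x_{j,r})^{-a_{ij}}\quad(j\ne i).
\end{equation}
The sigma function is entire in the invariants $g_2,g_3$, and the maps
\eqref{res} remain birational when the discriminant vanishes. By continuity,
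Theorem \ref{A} holds also for the trigonometric and rational degenerations of
$[z]$. The first gives $q$-difference systems.

Consider the rational case $[z]=z$, with $A$ symmetrizable. We regard all
$x_{i,r},c_{i,r}$ as independent variables, with the Poisson bracket of the
monopole space \cite{FKMM}. Its nonzero brackets are
\[
\{c_{i,r},x_{i,r}\}=-\frac{c_{i,r}}{\epsilon_i},\qquad
\{c_{i,r},c_{j,s}\}=\frac{a_{ij}}{\epsilon_i}\,
\frac{c_{i,r}c_{j,s}}{x_{i,r}-x_{j,s}}\quad((i,r)\ne(j,s)).
\]
Put $\varphi_i=\sum_rc_{i,r}$ and $F_i^0=\sum_rc_{i,r}/(z-x_{i,r})$. Then
$\epsilon_i\{\varphi_i,F_i^0\}=-(F_i^0)^2$, and
$\epsilon_i\{\varphi_i,c_{j,r}\}=-a_{ij}c_{j,r}F_i^0(x_{j,r})$ for $j\ne i$.
The flow of $\epsilon_i\{\varphi_i,\cdot\}$ at time $t$ is therefore
\begin{equation}\label{flow}
F_i^0\mapsto\frac{F_i^0}{1+tF_i^0},\qquad
c_{j,r}\mapsto c_{j,r}\bigl(1+tF_i^0(x_{j,r})\bigr)^{-a_{ij}} .
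\end{equation}
The image of $\varphi_j$ is a polynomial of degree $-a_{ij}$ in $t$. Hence the
$\varphi_i$ satisfy the Serre relations and generate a nilpotent Poisson
algebra in the sense of \cite{NY2}. Now take $t=\kappa(\alpha_i)/\varphi_i$.
Then $F_i=(1+tF_i^0)/t$ and $-1/F_i=-t+t^2F_i^0/(1+tF_i^0)$. So \eqref{res} is
\eqref{flow} followed by the rescaling $c_{j,r}\mapsto t^{a_{ij}}c_{j,r}$
$(j\in I)$, which is trivial on $X_\kappa$. Up to this rescaling, $s_i$ is
\[
\exp\Bigl(\frac{\lambda_i}{\varphi_i}\{\varphi_i,\cdot\}\Bigr),\qquad
\lambda_i=\epsilon_i\kappa(\alpha_i),
\]
combined with the reflection of the parameters. This is the transformation of
Noumi and Yamada.

\section{Realization of the Weyl group}

\subsection{A Cousin problem}

For $\omega\in\Gamma$ write $[z+\omega]=\pm e^{\eta(\omega)(z+\omega/2)}[z]$.
Let $\CM(a)$ be the space of meromorphic functions with
$G(z+\omega)=e^{\eta(\omega)a}G(z)$. Thus $F_i\in\CM(\kappa(\alpha_i))$.
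If $a\notin\Gamma$, an element of $\CM(a)$ is determined by its principal
parts, and these can be prescribed freely at finitely many points of $E$.
Explicitly,
\begin{equation}\label{cauchy}
G(z)=\sum_{x}\Res_{y=x}\Phi_a(z-y)\,G(y)\,dy,
\end{equation}
where $x$ runs over the poles of $G$ in $E$.

We call $\theta\in Y_\kappa$ {\em admissible} if every $\theta_i$ is nonzero
and $\theta_i,\theta_j$ have no common zero for adjacent $i,j$. Put
$J(x)=\{i:\theta_i(x)=0\}$. For admissible $\theta$, the $f_i$ with $i\in J(x)$
commute. Let $\widehat N$ be the exponential of the completion of $\frn_-$ with
respect to the height.

\begin{lem}\label{cousin}
For admissible $\theta$ there is a unique series $n=\sum_{\beta\in Q_+}n_\beta$
with $n_0=1$ and $n_\beta\in U(\frn_-)_{-\beta}\otimes\CM(\kappa(\beta))$ such
that, for every $x\in\BC$,
\begin{equation}\label{cond}
n(z)\exp\Bigl(-\sum_{i\in J(x)}F_i(z)f_i\Bigr)\quad
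\text{is holomorphic at }x.
\end{equation}
It takes values in $\widehat N$, and $n_{\alpha_i}=F_if_i$. It is given by
\eqref{rec} when the $\theta_i$ have pairwise no common zero.
\end{lem}
\pf
Condition \eqref{cond} says that $n$ has the same principal part at $x$ as
\begin{equation}\label{pp}
n\cdot\Bigl(1-\exp\bigl(-\textstyle\sum_{i\in J(x)}F_if_i\bigr)\Bigr).
\end{equation}
The component of weight $-\beta$ of \eqref{pp} lies in
$U(\frn_-)\otimes\CM(\kappa(\beta))$ and involves only those $n_{\beta'}$ with
$\hgt\beta'<\hgt\beta$. Since $\kappa(\beta)\notin\Gamma$ for $\beta\ne0$,
induction on the height gives existence and uniqueness. It also gives
$n_{\alpha_i}=F_if_i$, and \eqref{rec} follows from \eqref{cauchy}.

The same uniqueness holds in $U(\frn_-)\otimes U(\frn_-)$, graded by total
weight, with $f_i\otimes1+1\otimes f_i$ in place of $f_i$. Both $n\otimes n$
and the coproduct of $n$ solve that problem. Hence $n$ is group-like, that is,
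it lies in $\widehat N$.
\QED

We use this $n$ to define $v_k=\theta_k\,n\ket{k}$ for all admissible $\theta$.

\begin{lem}\label{entire}
The component of weight $\gamma$ of $v_k$ has coefficients in
$\Theta(\mu_k,\kappa(\gamma))$. Its top components are
\begin{equation}\label{top}
v_k=\theta_k\ket{k}+\tth_k\,f_k\ket{k}+(\text{lower weights}).
\end{equation}
\end{lem}
\pf
The quasi-periodicity and \eqref{top} are clear. Near $x$ we have
$n=r\exp(\sum_{i\in J(x)}F_if_i)$ with $r$ holomorphic. Since $f_i\ket{k}=0$
for $i\ne k$ and $f_k^2\ket{k}=0$, the vector $v_k$ equals
$r(\theta_k+\tth_kf_k)\ket{k}$ if $k\in J(x)$, and $r\,\theta_k\ket{k}$
otherwise. So it is holomorphic at $x$.
\QED

\subsection{Gauss decomposition}

Fix $i\in I$. Let $N_i$ be the exponential of the completed sum of the root
spaces of $\frn_-$ other than $\BC f_i$. Grade this sum by the height in the
$\alpha_j$ with $j\ne i$. The graded pieces are finite dimensional modules
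for the group $SL_2$ generated by $e_i,f_i$. Thus $N_i\rtimes SL_2$ is a
pro-algebraic group acting on each $\widehat L_k$. It contains
$\widehat N=N_i\rtimes\exp(\BC f_i)$ as a closed subgroup.

\begin{prop}\label{key}
Suppose that the functions $\tth_i$ and $\theta_j$ $(j\in I)$ have pairwise no
common zero. Then $v_k(S_i\theta;z)=\ds_i\,v_k(\theta;z)$ for all $k$.
\end{prop}
The hypothesis holds for general $\theta$, because $\kappa$ is generic.
\par\medskip
\pf
Put $F=F_i$ and $\theta'=S_i\theta$, so that $F_i'=-1/F$. By Lemma
\ref{cousin}, $n=u\exp(Ff_i)$ with $u(z)\in N_i$. In $SL_2$ we have
\[
\ds_i\exp(Ff_i)=\begin{pmatrix}F&1\\-1&0\end{pmatrix}=\exp(F_i'f_i)\,B,
\qquad B=F^{h_i}\exp(F^{-1}e_i).
\]
Define
\begin{equation}\label{nprime}
n'=\ds_i\,n\,B^{-1}=(\ds_i\,u\,\ds_i^{-1})\exp(F_i'f_i)\ \in\widehat N.
\end{equation}
We claim that $n'$ is the series of Lemma \ref{cousin} for $\theta'$.
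Conjugation by $\ds_i$ sends the weight $-\beta$ to $-s_i\beta$, so $n'$ has
the quasi-periodicity required for $\kappa s_i$. It remains to check
\eqref{cond} at each point $x$.

Let $x$ be a zero of $\theta_i\tth_i$. Then $u=n\exp(-Ff_i)$ is holomorphic at
$x$. This is \eqref{cond} if $\theta_i(x)=0$, and both factors are holomorphic
if $\tth_i(x)=0$. Hence $n'\exp(-F_i'f_i)$ is holomorphic at $x$. At a zero of
$\theta_i'=\tth_i$ this is the required condition. At a zero of $\theta_i$ the
function $F_i'$ is holomorphic, and so is $n'$, again as required.

At all other points $B^{\pm1}$ is holomorphic. If no $\theta_j$ vanishes at
$x$, then $n'$ is holomorphic there. Let $\theta_j(x)=0$ with $j\ne i$, and
write $n=r\exp(F_jf_j)$ with $r$ holomorphic. Since $[e_i,f_j]=0$, we have
$\Ad(B)f_j=F^{-a_{ij}}f_j$. Therefore
\[
n'=(\ds_i\,r\,B^{-1})\exp\bigl(F^{-a_{ij}}F_jf_j\bigr).
\]
By \eqref{def}, $F_j'-F^{-a_{ij}}F_j$ is holomorphic at $x$. Hence so is
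$n'\exp(-F_j'f_j)$, which proves the claim.

Finally $B\ket{k}=F^{\delta_{ik}}\ket{k}$ and
$\theta_k'=F^{\delta_{ik}}\theta_k$. Thus \eqref{nprime} gives
$\theta_k'\,n'\ket{k}=\ds_i\,\theta_k\,n\ket{k}$.
\QED

\noindent{\em Proof of Theorems {\rm\ref{A}(1)} and {\rm\ref{B}(1)}.}\quad
By \eqref{def}, $S_i^2$ only changes the signs of some components. So $S_i$ is
birational and $s_i^2=1$ on $X_\kappa$. Proposition \ref{key} is \eqref{lin}.
For general $\theta$ it gives
\[
v_k(S_{i_p}\cdots S_{i_1}\theta)=\ds_{i_p}\cdots\ds_{i_1}\,v_k(\theta).
\]
When $a_{ij}a_{ji}\le3$, the elements $e_i,f_i,e_j,f_j$ generate a semisimple
Lie algebra of rank two, which acts locally finitely on $L_k$. Hence $\ds_i$
and $\ds_j$ satisfy the braid relation of length $m_{ij}$ on $L_k$; see
\cite[Chapter 3]{K}. By \eqref{top} the vectors $v_k$ determine $\theta$, so
$S_i$ and $S_j$ satisfy the same braid relation. For $w=s_{i_1}\cdots s_{i_p}$,
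the components of weights $\Lambda_k$ and $s_k\Lambda_k$ in the last formula
give \eqref{sol}. The assertion $\tau_\gamma\in\Theta(\mu_k,\kappa(\gamma))$
is Lemma \ref{entire}.
\QED

\subsection{The symplectic form}

In \eqref{pair} we have $\sum dx_r=\sum dy_s=0$. So the form does not depend on
the representatives of the zeros modulo $\Gamma$, and it is a rational form on
the product of the two projective spaces. Since $\zeta$ is odd, and by
logarithmic differentiation of $g(x_r)=C\prod_s[x_r-y_s]$, we obtain
\begin{equation}\label{sym}
\br{f,g}=\br{g,f}=\sum_rd\log g(x_r)\wedge dx_r .
\end{equation}
In particular $\br{f,g}$ is closed, it is additive with respect to products in
$g$, and it depends only on $g$ modulo $f$.

The zeros $x_{i,r}$ of $\theta_i$, whose sum is fixed, and the values
$\tth_i(x_{i,r})$, taken up to a common factor for each $i$, are local
coordinates on $X_\kappa$. In these coordinates $\Omega$ is the sum of
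$\sum_{i,r}\epsilon_i\,d\log\tth_i(x_{i,r})\wedge dx_{i,r}$ and a form in the
$x$'s alone. Hence $\Omega$ is symplectic.

Under $s_i$ the term $\br{\theta_i,\tth_i}$ is unchanged, by symmetry. For
$j\ne i$, \eqref{def} and \eqref{sym} give
\[
\br{\theta_j',\tth_j'}=\br{\theta_j,\tth_j}
-a_{ij}\br{\theta_j,\tth_i}+a_{ij}\br{\theta_j,\theta_i},\qquad
\br{\theta_i',\theta_j'}=\br{\tth_i,\theta_j}.
\]
So $\br{\theta_j,\tth_j}+a_{ij}\br{\theta_i,\theta_j}$ is invariant. The
remaining terms of $\Omega$ involve only the $\theta_j$ with $j\ne i$. This
proves Theorem \ref{A}(2).

\section{Regularity of the $\tau$-functions}

We prove Theorem \ref{B}(2). By \eqref{rec}, $n_\beta$ is a polynomial of
degree $b_j$ in $F_j$ for each $j$. This gives the polynomiality in $\tth$ and
the degrees of homogeneity. An element of $\Theta(\mu_k,\kappa(\gamma))$ is
determined by its values at $\mu_k$ general points. It is therefore enough to
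study $n_\beta(z)$ for $z$ away from the zeros of the $\theta_i$.

Fix an admissible point $\theta^0$. Around each $x\in E$ with
$J(x)\ne\emptyset$ draw a small disc $D$, and put $J_D=J(x)$. The $f_i$ with
$i\in J_D$ commute. So for $\theta$ near $\theta^0$, condition \eqref{cond} at
all points of $D$ says that $n\exp(-\sum_{i\in J_D}F_if_i)$ is holomorphic on
$D$. By \eqref{cauchy}, for $z$ outside the discs and $\beta\ne0$,
\begin{equation}\label{contour}
n_\beta(z)=\sum_D\frac1{2\pi\sqrt{-1}}\oint_{\partial D}
\Phi_{\kappa(\beta)}(z-y)
\Bigl(n(y)\bigl(1-e^{-\sum_{i\in J_D}F_i(y)f_i}\bigr)\Bigr)_\beta\,dy .
\end{equation}
The discs can be taken arbitrarily small. Induction on the height now shows
that $n_\beta(z)$ is holomorphic in $\theta$ near $\theta^0$. Thus
$\tau_\gamma$ is holomorphic outside the $\Delta_{ij}$.

Next take a general point of $\Delta_{ij}$. There one simple zero $x$ of
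$\theta_i$ meets one simple zero $x'$ of $\theta_j$. As $\kappa$ is generic, no
other $\theta_l$ vanishes at this point of $E$, and no other adjacent zeros
meet. The function $t=x'-x$ is a local equation of $\Delta_{ij}$. For small
$\varepsilon>0$, use discs of radius $\varepsilon|t|$ around $x$ and $x'$, and
fixed discs of radius $\varepsilon$ around the other zeros. We claim that,
for each such $\varepsilon$,
\begin{equation}\label{est}
n_\beta(z)=O\bigl(|t|^{-\hgt\beta}\bigr)
\end{equation}
uniformly for bounded $z$ outside these open discs and their translates by
$\Gamma$.

We argue by induction on the height, and apply \eqref{contour} with the discs
for $\varepsilon/2$. On the two shrinking circles, $F_i$ and $F_j$ are
$O(|t|^{-1})$. So the last factor of the integrand is $O(|t|^{-\hgt\beta})$ by
the induction hypothesis. The kernel $\Phi$ is $O(|t|^{-1})$ and the length is
$O(|t|)$. On the fixed circles the kernel and the $F_l$ are bounded. This proves
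\eqref{est}.

Hence $t^{\hgt\beta}\tau_\gamma$ is holomorphic at general points of
$\Delta_{ij}$. By the extension theorems of Riemann and Hartogs, the
coefficients of $\tau_\gamma$ are meromorphic sections of a line bundle on
$X_\kappa$, with poles of order at most $\hgt\beta$ along the $\Delta_{ij}$ and
no others. They are rational because $X_\kappa$ is projective. \QED

\section{Spaces of initial conditions and degree growth}

\subsection{Confinement of singularities}

In this subsection $\mu_i\ge2$ for all $i$. We work on the affine space
$Y_\kappa$, where the loci $\theta_i=0$ and $\tth_i=0$ have codimension at
least two. We use the same letters $\Delta_{ij},C_{ij},\CE_{ij}$ for the
corresponding cones. Let $\widetilde Y_\kappa$ be obtained from $Y_\kappa$ by
the modifications \eqref{blow}. Up to codimension two it is a torsor over
$\widetilde X_\kappa$. Its prime divisors are the $\CE_{ij}$ and the prime
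divisors of $Y_\kappa$ other than the $\Delta_{ij}$.

\begin{prop}\label{conf}
The map $S_i:\widetilde Y_\kappa\dashrightarrow\widetilde Y_{\kappa s_i}$ is an
isomorphism in codimension one.
\end{prop}
\pf
We show that $S_i$ is a local isomorphism at the general point of each prime
divisor. This suffices, since $S_i^{-1}$ differs from $S_i$ only by signs.

For $j$ adjacent to $i$, let $\widetilde\Delta_{ij}$ be the hypersurface where
$\tth_i$ and $\theta_j$ have a common zero. Let $U\subset Y_\kappa$ be the
complement of the $\Delta_{ij}$ and $\widetilde\Delta_{ij}$, for the fixed $i$
and all such $j$. By \eqref{def}, $S_i$ maps $U$ isomorphically onto the
corresponding open subset of $Y_{\kappa s_i}$. Where the zeros $x_{l,r}$ of
$\theta_l$ $(l\ne i)$ are simple, we use $c_{l,r}=\tth_l(x_{l,r})$ as
coordinates for $\tth_l$. Then $S_i$ is the exchange
$(\theta_i,\tth_i)\mapsto(\tth_i,-\theta_i)$ together with
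\begin{equation}\label{diag}
c_{l,r}\mapsto c_{l,r}\,F_i(x_{l,r})^{-a_{il}} .
\end{equation}
There are five kinds of divisors.

(a) {\em A divisor of $Y_\kappa$ that meets $U$ and is not a $\Delta_{kl}$.}
Its image is a divisor of the same kind, because $S_i$ fixes $\theta_k$ for
$k\ne i$.

(b) {\em $\CE_{kl}$ with $i\notin\{k,l\}$.} The general point of $C_{kl}$ lies
in $U$. There $S_i$ preserves $t$ and multiplies $c$ by a unit. So it preserves
the ideal \eqref{blow} and maps $\CE_{kl}$ to $\CE_{kl}$.

(c) {\em $\widetilde\Delta_{ij}$.} At its general point one zero
$\widetilde x$ of $\tth_i$ meets one zero $x'$ of $\theta_j$. Put
$t=x'-\widetilde x$ and $c=\tth_j(x')$. All the factors in \eqref{diag} are
units except one, which multiplies $c$ by $t^{-a_{ij}}$ times a unit. Since
$\theta_i'=\tth_i$, this is a local isomorphism onto the chart of
\eqref{blow}. It sends $\widetilde\Delta_{ij}$ to $\CE_{ij}$.

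(d) {\em $\CE_{ij}$.} By (c), applied to the inverse map, it is sent to
$\widetilde\Delta_{ij}$.

(e) {\em $\CE_{ji}$.} Near the general point of $C_{ji}$, three simple zeros
$x,\widetilde x,x'$ of $\theta_i,\tth_i,\theta_j$ are close together. Put
$m=-a_{ji}$ and $t=x-x'$. Since $\tth_i(x)$ is a unit times $x-\widetilde x$,
the chart of $\CE_{ji}$ has coordinates $t$ and $\xi=(x-\widetilde x)/t^m$.
The function
\[
\nu=\frac{\widetilde x-x'}{x-x'}=1-\xi\,t^{m-1}
\]
is a unit at the general point of $\CE_{ji}$. The exchange of $x$ and
$\widetilde x$ is the involution $(t,\xi)\mapsto(\nu t,-\nu^{-m}\xi)$, which is
regular there and preserves $\{t=0\}$. Moreover $F_i(x')$ is a unit times
$\nu$. So all the factors in \eqref{diag} are units, and $\CE_{ji}$ is sent to
$\CE_{ji}$.
\QED

\subsection{Proof of Theorem \ref{C}}

Let $\mu$ be arbitrary, and let $R$ be an equation of the union of the
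$\Delta_{ij}$ in $X_\kappa$. By Theorem \ref{B}(2), for
$\gamma=\Lambda_k-\beta$ the vector $R^{\hgt\beta}\tau_\gamma$ is polynomial on
$X_\kappa$, with partial degrees $O(\hgt\beta+1)$. For any $\lambda\in P$,
\begin{equation}\label{cocycle}
\lambda-w\lambda=\sum_k\br{h_k,\lambda}\,(\Lambda_k-w\Lambda_k),
\end{equation}
because $\lambda-\sum_k\br{h_k,\lambda}\Lambda_k$ is $W$-invariant. Hence the
weights in \eqref{sol} have $\hgt\beta=O(|w|+1)$. This proves the upper bound.

Now let $\mu_i\ge2$ for all $i$. By Proposition \ref{conf}, each $w$ is an
isomorphism in codimension one, both on $\widetilde Y$ and on $\widetilde X$.
The group $\Pic\widetilde X_\kappa$ is generated by $P$ and the classes
$[\CE_{ij}]$, subject only to $[\Delta_{ij}]=[\CE_{ij}]+[\CE_{ji}]$. So $P$
embeds in it.

The vector $\theta_k$ is regular and nonzero at the general point of every
divisor of $\widetilde Y_{\kappa w}$. The same is then true of its pull-back
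$\pm\tau_{w\Lambda_k}$ on $\widetilde Y_\kappa$. By the degrees in Theorem
\ref{B}(2), the coefficients of $\tau_\gamma$ are sections of the line bundle
$\gamma$. Therefore $\Lambda_k$ pulls back to $w\Lambda_k$. Likewise
$s_k\Lambda_k$ pulls back to $ws_k\Lambda_k$. These classes generate $P$, which
proves (1).

It also follows that $\tau_{w\Lambda_k}$ has no divisor of zeros or poles on
$Y_\kappa$ other than the $\Delta_{ij}$. Their equations do not involve $\tth$.
Passing to lowest terms thus leaves the degree $b_j$ in $\tth_j$ unchanged.
This is (2).

The vectors $\Lambda_k-w\Lambda_k$ lie in $Q_+$. So by \eqref{cocycle},
$|w|+1$ is comparable to the norm of $w$ on $P$, and hence so is $\deg w$.
Since $W$ acts trivially on $P/Q$, the spectral radii on $P$ and $Q$ agree.
This gives the first assertion of (3). For a translation $w\ne1$ of an affine
Weyl group, $\hgt(\Lambda_k-w^p\Lambda_k)$ is a quadratic polynomial in $p$
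with positive leading coefficient \cite[\S6.5]{K}. This gives the second.
\QED

\section{The second Weyl group}

We prove Theorem \ref{D}. The congruence
$\tth_i\theta_i^*\equiv-\pi_i\bmod\theta_i$ is symmetric in $\tth_i$ and
$\theta_i^*$, so $\iota$ is a birational involution. By \eqref{sym},
\[
\br{\theta_i,\theta_i^*}=-\br{\theta_i,\tth_i}
-\sum_{j\ne i}a_{ji}\br{\theta_i,\theta_j}.
\]
Multiplying by $\epsilon_i$ and summing over $i$ gives $\iota^*\Omega=-\Omega$.

Put $s_j^*=\iota s_j\iota$. The $\alpha_i^*$ are $W$-invariant. Hence $s_j^*$
acts on $P$ by fixing all the $\alpha_i$ and sending $\Lambda_i$ to
$\Lambda_i-\delta_{ij}\alpha_j^*$, and it commutes with $W$ on $P$. So the
theta functions compared below lie in the same spaces, and by interpolation it
is enough to check congruences.

Define $\tth_j^*\in\Theta(\mu_j,\kappa(\Lambda_j-\alpha_j-\alpha_j^*))$ by
\begin{equation}\label{det}
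\theta_j\,\tth_j^*-\tth_j\,\theta_j^*=\pi_j .
\end{equation}
We claim that $s_j^*$ replaces $(\theta_j,\tth_j)$ by $(\theta_j^*,\tth_j^*)$
and fixes all other components of $X_\kappa$. Indeed, $\iota$ followed by $s_j$
gives $(\theta_j^*,\theta_j)$ at the node $j$. The second $\iota$ turns this
into $(\theta_j^*,\tth_j^*)$, by \eqref{det}. At a node $l\ne j$, the middle
map $s_j$ multiplies both $\theta_l^*$ (modulo $\theta_l$) and $\pi_l$ by
$(\theta_j^*/\theta_j)^{-a_{jl}}$. So the second $\iota$ restores $\tth_l$.

Let $i\ne j$. The map $s_i$ multiplies both $\tth_j$ (modulo $\theta_j$) and
$\pi_j$ by $F_i^{-a_{ij}}$. It therefore preserves $\theta_j^*$, and by
\eqref{det} it multiplies $\tth_j^*$ by $F_i^{-a_{ij}}$ modulo $\theta_j^*$.
This is exactly the rule \eqref{def} for the pair $(\theta_j^*,\tth_j^*)$.
The other nodes are not affected by $s_j^*$. Hence $s_i$ commutes with $s_j^*$.

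Finally let $i=j$. At the node $j$, the maps $s_j$ and $s_j^*$ exchange the
rows and the columns of the matrix with determinant \eqref{det}, so they
commute there. At an adjacent node $l$, \eqref{det} gives
$\tth_j^*/\theta_j^*\equiv F_j\bmod\theta_l$. So both compositions multiply
$\tth_l$ by the same factor. \QED

\section{Concluding remarks}

The birational Weyl group action of Noumi and Yamada and Sakai's elliptic
Painlev\'e equation come from one linear action, namely that of the operators
$\ds_i$ on the theta-function-valued vectors $v_k(z)$. The relations of
Theorems \ref{A} and \ref{D} extend by continuity to special parameters
wherever the maps involved are defined and birational. We close with two
directions which this paper leaves open.

\par\smallskip\noindent
(1) The integrability established here for affine type consists of the
linearization, the confinement of singularities and the quadratic degree
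growth. We have not proved Liouville integrability in the autonomous case
$\kappa(\delta)=0$. There Lemma \ref{cousin} is obstructed at the imaginary
roots, and the obstructions are natural candidates for the first integrals.

\par\smallskip\noindent
(2) The braid relation of type $A_2$ resembles a classical limit of Rains'
transformation between elliptic hypergeometric integrals of type $A$
\cite{R1}. Gaiotto and Kim \cite{GK} used such identities to obtain Weyl group
relations among duality walls. A quantization of \eqref{def} for multiply laced
diagrams may lead to new transformations of types $B_2$ and $G_2$.

\end{document}
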